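\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\Si}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\pd}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fo}{\mathfrak o}
\newcommand{\ff}{\mathfrak f}
\newcommand{\bp}{\mathbf p}
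\newcommand{\e}{\mathrm e}
\newcommand{\ip}{\mathbin{\lrcorner}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\rot}{curl}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Runge approximation and knots in steady viscous flows]{Runge approximation, knots and links\\ for steady solutions of the Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Lax--Malgrange approximation theorem holds for the steady Navier--Stokes equations in three dimensions, without any smallness assumption: a solution defined near a compact set with connected complement can be approximated in any $C^r$ norm by solutions defined in all of $\RR^3$. It follows that every locally finite link is realized, up to a small diffeomorphism, by stream lines, vortex lines and vortex tubes of an unforced steady viscous flow in $\RR^3$. The equations also turn out to be solvable in every open set for every smooth force.
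\end{abstract}
\maketitle

\section{Introduction}

By a \emph{steady flow} with force $F$ in an open subset of $\RR^3$ we mean a smooth vector field $u$ that solves the Navier--Stokes equations
\begin{equation}\label{NS}
-\nu\De u+(u\cdot\nabla)u+\nabla P=F\,,\qquad \Div u=0
\end{equation}
for some smooth pressure $P$. The viscosity $\nu>0$ is arbitrary and fixed. The integral curves of $u$ and of $\rot u$ are the \emph{stream lines} and the \emph{vortex lines}. A solid torus whose boundary is made of such lines is a \emph{stream tube} or a \emph{vortex tube}.

The question of which knots can occur in a fluid at equilibrium goes back to Kelvin and was revived by Moffatt~\cite{Mo85}. For an ideal fluid ($\nu=0$) much is now known. Enciso and Peralta-Salas realized every locally finite link by vortex lines of a steady Euler flow in $\RR^3$~\cite{EP12}, and every finite link by thin vortex tubes~\cite{EP15}. Later developments include flows with universal dynamics~\cite{BFP23} and counterexamples to Grad's conjecture of any knot type~\cite{EPP26}. The proofs in~\cite{EP12,EP15} use that Beltrami fields, which satisfy the \emph{linear} equation $\rot u=\lambda u$, are steady Euler flows. One builds a solution near the link and makes it global with the Lax--Malgrange theorem~\cite{La56,Ma56}, the analog of Runge's theorem for linear elliptic equations.

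These flows do not survive viscosity, however small. Integrating~\eqref{NS} with $F=0$ along a closed stream line gives $\oint\De u\cdot dl=0$, whereas for a Beltrami field this integral is $-\lambda^2\oint u\cdot dl\neq0$. Hence no unforced steady viscous flow is $C^2$-close to a Beltrami field near a hyperbolic closed stream line. Knotted vortices have been obtained in time-dependent viscous flows on the torus~\cite{ELP17}, and there are Runge theorems for the linear Stokes system~\cite{HS24,Hi25}. We know of no approximation theorem for~\eqref{NS}, and of no unforced steady viscous flow in $\RR^3$ with prescribed knots.

The obstacle is that Runge approximation is a large-data problem even when the given local solution is small, because good approximants are enormous away from the compact set. The implicit function theorem only reaches small perturbations on bounded domains. For minimal surfaces one can use the Weierstrass representation~\cite{AL12}, but~\eqref{NS} has nothing of the kind. Our main result is that the linear theorem nevertheless remains true, with the same topological hypothesis.

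\begin{theorem}\label{T.main}
Let $\Om\subset\RR^3$ be open, let $F\in C^\infty(\Om,\RR^3)$, and let $K\subset\Om$ be a compact set such that no component of $\Om\setminus K$ is relatively compact in $\Om$. If $v$ is a steady flow with force $F$ in a neighborhood of $K$, then for any integer $r$ and any $\eta>0$ there is a steady flow $u$ with force $F$ in all of $\Om$ such that $\|u-v\|_{C^r(K)}<\eta$.
\end{theorem}

When $\Om=\RR^3$ the hypothesis says that $\RR^3\setminus K$ is connected. There is no restriction on the Reynolds number of $v$. Thus any robust feature that an unforced steady flow displays on such a set, whatever walls drive it, is also displayed by an unforced steady flow in the whole space. In particular, we obtain viscous counterparts of the realization theorems of~\cite{EP12,EP15}. A link is a disjoint union of smoothly embedded circles.

\begin{theorem}\label{T.knots}
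Let $L\subset\RR^3$ be a locally finite link. There are a steady flow $u$ in $\RR^3$ with $F=0$ and diffeomorphisms $\Phi_1,\Phi_2$ of $\RR^3$, as close to the identity as desired in any $C^r$ norm, such that $\Phi_1(L)$ consists of stream lines of $u$ and $\Phi_2(L)$ consists of vortex lines of $u$. Each of these lines is the core of arbitrarily thin stream tubes or vortex tubes, respectively.
\end{theorem}

The case $K=\emptyset$ of Theorem~\ref{T.main} is a nonlinear version of Malgrange's existence theorem. Leray's method~\cite{Le33,Ga11} needs the force to lie in the dual of the energy space. Here it may grow arbitrarily fast at the boundary or at infinity.

\begin{corollary}
For every open set $\Om\subset\RR^3$ and every $F\in C^\infty(\Om,\RR^3)$, Eq.~\eqref{NS} has a smooth solution in $\Om$.
\end{corollary}

Section~\ref{S.strategy} describes the ideas. Theorem~\ref{T.main} is proved in Section~\ref{S.proof}, modulo four results established in Sections~\ref{S.fast}--\ref{S.push}. Theorem~\ref{T.knots} and other consequences are derived in Section~\ref{S.examples}.

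As in~\cite{EP12}, we obtain no bound on the solutions at infinity. Finite energy is impossible, and in fact every unforced steady flow in $L^{9/2}(\RR^3)$ vanishes~\cite[Section X.9]{Ga11}. Our theorem says nothing about the Liouville problem for bounded flows~\cite{KNSS09}.

\section{Strategy of proof}\label{S.strategy}

If we cut off the local solution, we get a global one at the price of an unwanted force supported outside $K$. As in Runge's pole pushing, we split this force into pieces of small support and carry each piece away along a path. The elementary move replaces a force supported in a solid torus $T$ by one supported very near its core circle $\Ga$, while hardly changing the flow outside $T$. Each move makes the flow much larger, so it is essential that the size of $T$ does not depend on the flow.

To make the move we add an irrotational field $U$, singular on $\Ga$, which oscillates with a high frequency $k$. It solves~\eqref{NS} with zero force off $\Ga$. It is exponentially small outside $T$ and exponentially large inside, with a transition layer of width $1/k$. The fluid leaves $\Ga$ along $k$ \emph{inflow sheets}, turns around in the layer and returns to $\Ga$ along $k$ \emph{wakes}. The inflow sheets bring whatever vorticity is needed in the layer, and the wakes remove the vorticity created there.

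There are three difficulties. The field $U$ stretches vorticity by factors that are exponentially large in $k$. In the layer, viscosity and transport are of the same order, so neither is a perturbation. Finally, the vorticity inside $T$ is huge, and the Biot--Savart law would transmit its effect to the exterior. We deal with them in six steps.

\begin{enumerate}
\item We define $U$ and weighted spaces adapted to its inflow sheets and wakes.
\item We solve the equation linearized at $U$ where $U$ is large (Lemma~\ref{L.fast}). Smooth sources on the inflow sheets are removed by transport equations, and the rest by a barrier.
\item We solve it in the layer, with a solution that decays toward the exterior on the scale $1/k$ (Lemma~\ref{L.layer}). This gives a right inverse bounded uniformly in $k$ (Theorem~\ref{T.linear}).
\item A Carleman estimate provides a velocity that has the given vorticity and is small outside $T$ (Lemma~\ref{L.velocity}).
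\item The resulting velocities are at most a small power of the size of $U$. The nonlinear terms are therefore negligible, and a contraction yields the elementary move (Theorem~\ref{T.push}).
\item We push the force away and exhaust $\Om$.
\end{enumerate}

The idea of overpowering the nonlinearity with a large potential flow comes from Coron's return method in control theory~\cite{Co96,CF96}; see also~\cite{GH12}. There the potential flow depends on time and flushes the whole domain. Here it must be steady and invisible on $K$, which is what produces the layer. The conjugation by $\e^{h/2}$ and the commutation relations in Section~\ref{S.layer} are those of the Witten Laplacian~\cite{Wi82}. The passage from approximation to knots follows the scheme of~\cite{EP12}.

\section{Proof of the main theorem}\label{S.proof}

By scaling we take $\nu=1$. We identify vector fields with $1$-forms through the Euclidean metric, and $\De$ denotes the Euclidean Laplacian. The momentum equation says that $\cN(u)-F$ is exact, where
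\[
\cN(u):=-\De u+\rot u\times u=-\De u+i_u\,du\,.
\]

\subsubsection*{Step 1 (A large irrotational flow)}

Let $\Ga$ be the horizontal unit circle and let $(\tau,\sigma,\phi)$ be toroidal coordinates. With $\lambda:=(\cosh\tau-\cos\sigma)^{-1}$, the distance to the vertical axis is $\rho=\lambda\sinh\tau$, the height is $\lambda\sin\sigma$, and the Euclidean metric is $\lambda^2(d\tau^2+d\sigma^2+\sinh^2\tau\,d\phi^2)$. The function $\lambda$ is smooth and positive off $\Ga=\{\tau=\infty\}$. Let
\[
T=T(\Ga):=\{3<\tau\leq\infty\}\,.
\]
For any other circle we define $T(\Ga)$ by similarity. Fix a number $\tau_1\geq5$ and a ball $B\supset\{\tau\geq2\}$ centered at the origin, and put $D:=2B\cap\{\tau<\tau_1+2\}$. All statements below are for sufficiently large integers $k$, and \emph{constants never depend on $k$}.

Let $A(\tau)$ be the solution of $A''=(k^2+\frac34\sinh^{-2}\tau)A$ that is $O(\tau^{3/2})$ at $0$ and has $A(3)=1$. It is positive, increasing and convex. The function $R:=A'/A-k$ tends to $+\infty$ at $0$ and satisfies $R'+2kR+R^2=\frac34\sinh^{-2}\tau$. Hence $R>0$. Dropping the term $2kR$ gives $R(3/2)\lesssim1$. Dropping $R^2$ then gives $R\lesssim1/k$ on $[2,\infty)$ and $\int_2^\infty R\lesssim1/k$. Differentiating the equation, $R^{(j)}=O(k^{j-1})$ there. We set
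\[
\Psi:=\sqrt\rho\,A(\tau)\sin k\sigma\,,\qquad U:=\pm\rot(\Psi\nabla\phi)\,.
\]
The equation for $A$ says that $\Psi/\sqrt\rho$ is annihilated by $\De_2-\frac34\rho^{-2}$, with $\De_2$ the flat Laplacian of the meridian half-plane. This means that the components of $\Psi\nabla\phi$ are harmonic. They are bounded near the axis, so $U$ is smooth, irrotational and divergence-free in $\RR^3\setminus\Ga$. On compact subsets of $\{\tau<3\}$ it is $O(\e^{-ck})$, with all its derivatives.

On $\{2\leq\tau<\infty\}$ we use the coordinates
\[
x:=\log\frac{A(\tau)}{\sqrt\rho}=k(\tau-3)+O(1)\,,\qquad y:=k\sigma\,,\qquad z:=(k\sinh3)\,\phi\,,
\]
and we write $N:=\e^x$, so that $\Psi=\rho N\sin y$. A set of the form $\{x\leq c\}$ is understood to contain $\{\tau<2\}$, where we put $N:=0$. Let $\ell:=\lambda/k$ and let $\hat g$ be $\ell^{-2}$ times the Euclidean metric. For the right choice of sign in $U$ we have $\ell^2U=(k^2\rho)^{-1}(\Psi_\sigma\pd_\tau-\Psi_\tau\pd_\sigma)$. Therefore
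\begin{equation}\label{geom}
\begin{gathered}
\hat g=dx^2+dy^2+\frac{\sinh^2\tau}{\sinh^23}\,dz^2+O(1/k)\,,\qquad d\log\ell=O(1/k)\,,\\
\ell^2U=N\big(\cos y+O(1/k)\big)\,\pd_x-N\big(1+O(1/k)\big)\sin y\;\pd_y\,.
\end{gathered}
\end{equation}
The errors do not depend on $z$, and their derivatives obey the same bounds, uniformly in $\tau\geq2$. In particular the operator norm of the Euclidean Jacobian satisfies $\ell^2\|DU\|=N(1+O(1/k))$. The inflow sheets are $y=\pi$ and the wakes are $y=0$, modulo $2\pi$.

From now on \emph{norms and covariant derivatives of forms are taken with respect to $\hat g$}, unless we say otherwise. The Euclidean length of a $p$-form $m$ is thus $\ell^{-p}|m|$. We write $|m|_n:=\sum_{j\leq n}|\nabla^jm|$, and $|m|_{n+1/2}$ also includes the $\frac12$-H\"older seminorm of $\nabla^nm$ on the unit ball around the point. The basic operator is
\[
\cL:=\ell^2(-\De+\Lie_U)\,.
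\]
We write $f\equiv f'$ if $\ell^{-2}(f-f')$ is exact. Note that $\ell^{-2}\cL$ commutes with $d$, and that $\cL m\equiv\ell^2(-\De m+i_Udm)$ for $1$-forms.

Let $\ep\in(0,\frac1{100})$ be a constant, depending only on $\tau_1$, whose value is given in Section~\ref{S.velocity}. Fix a smooth, even, $2\pi$-periodic function $a(y)$ with
\[
a'<0\ \text{ on }(0,\pi)\,,\qquad a(0)=2\ep\,,\qquad a(7\pi/8)=\ep\,,\qquad a(\pi)=-2\,.
\]
Put $q:=N\sin^2(y/2)$, $\mu:=|\sin(y/2)|+N^{-1/2}$ and
\[
W:=N^{a(y)+1/2}\,G(q)\,,\qquad G(q):=\e^{-q}+\tfrac\ep4\,\e^{-4/\ep}\,(1+q)^{-1/2}\,.
\]
For $x\geq0$ the weight $W$ is comparable to $N^{a(y)}/\mu$, so $N^{-2}\lesssim W\lesssim N^{2\ep}/\mu$.

The following Banach spaces involve constants $x_0\geq1$ and $\de_0\in(0,1)$, which are fixed in Steps~2 and~3. In each case the norm is the least admissible $C$. A decomposition into a smooth part and a rough part (superscripts $s$ and $r$) is part of the data, and all the decompositions we make are linear. There are three spaces of forces, which are $1$-forms:
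\begin{itemize}
\item[$\cO$:] $o$ is supported in $\overline{2B}\cap\{x\leq0\}$, and $k\,\big\||o|\big\|_{L^{12}(\RR^3)}+\sup|o|_{1/2}\leq C$. The integral is with respect to Lebesgue measure.
\item[$\cE$:] $e$ is supported in $\{-k/3\leq x\leq x_0+5\}$, and $|e|_{3/2}\leq CN$.
\item[$\cG$:] $g=g^s+g^r$, both parts are supported in $\{x\geq x_0+4\}$, and
\[
|g^s|_{80}\leq CN^{1+\ep}\,,\qquad |g^r|+|dg^r|\leq CNW\,.
\]
\end{itemize}
We set $\cF:=\cE\oplus\cG$, and a pair in $\cF$ also stands for the sum of its entries. Vorticities and velocities are measured as follows:
\begin{itemize}
\item[$\cX$:] $\om$ is a $2$-form supported in $\{x\geq-k/2\}$, with $|\om|_{3/2}\leq CN^{\de_0}$ for $x\leq x_0+7$. For $x\geq x_0+3$ we have $\om=\om^s+\om^r$ with
\[
|\om^s|_{50}\leq CN^\ep\,,\qquad |\om^r|+N^{-3/4}|\nabla\om^r|\leq CW\,.
\]
\item[$\cY$:] $w$ is a $1$-form on $D$, with $|w|_{3/2}\leq C$ for $x\leq x_0+5$. For $x\geq x_0+4$ we have $|w|\leq CN^{1/20}$, $|\nabla w|\leq CN^{3/4}$ and $w=w^s+w^r$ with
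\[
|w^s|_{50}\leq CN^{1/20}\,,\qquad |w^r|_1\leq CN^{3/4}W\,.
\]
\end{itemize}

\subsubsection*{Step 2 (The linear problem where the flow is fast)}

Inside the torus we can invert $\cL$, up to an error located in the transition layer. The proof is in Section~\ref{S.fast}.

\begin{lemma}\label{L.fast}
There are constants $x_0$ and $C_0$, independent of $\de_0$, with the following property. To each $g\in\cG$ one can assign linearly a $C^1$ $1$-form $m$ supported in $\{x\geq x_0\}$ and an error $e\in\cE$ such that
\[
\cL m=g+e\,,\qquad \|dm\|_\cX+\|e\|_\cE\leq C_0\|g\|_\cG\,.
\]
\end{lemma}

\subsubsection*{Step 3 (The linear problem in the transition layer)}

The next lemma, proved in Section~\ref{S.layer}, says that a force in the layer can be absorbed with almost no effect on the exterior.

\begin{lemma}\label{L.layer}
For each $\eta>0$ there are $\de_0$ and $C$ with the following property. To each $e\in\cE$ one can assign linearly a $C^1$ $1$-form $m$ supported in $\{x\geq-k/2\}$ and errors $f\in\cF$, $o\in\cO$ such that
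\[
\cL m\equiv e+f+o\,,\qquad \|f\|_\cF\leq\eta\|e\|_\cE\,,\qquad \|dm\|_\cX+k^{1/12}\|o\|_\cO\leq C\|e\|_\cE\,.
\]
\end{lemma}

Take $\eta:=1/(2+2C_0)$, which fixes $\de_0$. Given $f=(e,g)\in\cF$, apply Lemma~\ref{L.fast} to $g$, and then Lemma~\ref{L.layer} to $e$ minus the resulting error. This gives $\cL m\equiv f+\mathcal Tf+o$, where $\mathcal T$ is an operator on $\cF$ of norm at most $\frac12$. Replacing $f$ by $(1+\mathcal T)^{-1}f$, we get the following.

\begin{theorem}\label{T.linear}
There are linear maps $\mathcal S$ and $\mathcal R$ on $\cF$ such that $\mathcal Sf$ is a $C^1$ $1$-form supported in $\{x\geq-k/2\}$ and
\[
\cL\mathcal Sf\equiv f+\mathcal Rf\,,\qquad \|d\mathcal Sf\|_\cX+k^{1/12}\|\mathcal Rf\|_\cO\lesssim\|f\|_\cF\,.
\]
\end{theorem}

\subsubsection*{Step 4 (Recovering the velocity)}

The form $\mathcal Sf$ is not divergence-free. We correct it with a gradient, which we allow to be singular near $\Ga$. The proof is in Section~\ref{S.velocity}.

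\begin{lemma}\label{L.velocity}
Let $m$ be a $C^1$ $1$-form supported in $\{x\geq-k/2\}$ with $dm\in\cX$. There is a divergence-free field $w$ in $D$, depending linearly on $m$ and with zero flux across the torus $\{\tau=\tau_1\}$, such that $w-m$ is exact and
\[
\|w\|_\cY\lesssim k^{1/2}\|dm\|_\cX\,.
\]
\end{lemma}

\subsubsection*{Step 5 (Moving a force)}

The elementary move is proved in Section~\ref{S.push}. In this step and the next, norms are Euclidean.

\begin{theorem}\label{T.push}
Let $\Ga$ be a circle, $T'$ a neighborhood of $\Ga$, $K$ a compact set disjoint from $\overline{T(\Ga)}$, and $B$ a ball. Let $u$ be any smooth vector field in $\RR^3$, and let $F_0\in C_c^\infty(T(\Ga),\RR^3)$. For any $r$ and $\eta>0$ there are a smooth field $u'$ in $\RR^3$ and $F_1\in C^\infty_c(T',\RR^3)$ such that $\|u'-u\|_{C^r(K)}<\eta$ and, in $B$,
\[
\Div u'=\Div u\qquad\text{and}\qquad \cN(u')-\cN(u)-F_0+F_1\ \text{ is a gradient.}
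\]
\end{theorem}

\subsubsection*{Step 6 (Construction of the global flow)}

Let $K'$ be a compact set with $K\subset K'\subset\Om$. We first approximate $v$ on $K$ by a steady flow defined near $K'$.

Every component of $\RR^3\setminus K$ contains points outside $K'$. Indeed, a bounded component contained in $\Om$ would be a relatively compact component of $\Om\setminus K$. Cut off $v$ and its pressure outside a neighborhood of $K$. The divergence of the resulting field is supported in finitely many components of $\RR^3\setminus K$. In each of them we add to it a bump function supported outside $K'$, so that the sum has zero integral, and we write the sum as the divergence of a field compactly supported in that component. Subtracting these fields, we get a compactly supported smooth field $u$ that equals $v$ near $K$ and is divergence-free near $K'$. If $\chi\in C^\infty_c(\Om)$ equals $1$ near $K'$, then
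\begin{equation}\label{resid}
\cN(u)+\nabla\Pi=\chi F-E
\end{equation}
for some function $\Pi$ and some $E\in C^\infty_c(\RR^3\setminus K,\RR^3)$.

Each point $\bp$ of the support of $E$ can be joined to a point outside $K'$ by a path that avoids $K$. Translating a small circle along this path, we find circles $\Ga_0,\dots,\Ga_n$ such that
\[
\bp\in T(\Ga_0)\,,\qquad \Ga_j\subset T(\Ga_{j+1})\,,\qquad \overline{T(\Ga_j)}\cap K=\emptyset\,,\qquad \overline{T(\Ga_n)}\cap K'=\emptyset\,.
\]
With a partition of unity, write $E$ as a finite sum of fields $E_i$, each supported in the first torus of such a chain. Let $B$ contain $K'$ and all these tori. Theorem~\ref{T.push}, with $F_0=E_i$ and $T'=T(\Ga_1)$, modifies $u$ so that~\eqref{resid} still holds in $B$ with $E_i$ replaced by a field supported in $T(\Ga_1)$. The other pieces and $\Div u$ do not change. After finitely many moves all the pieces are supported outside $K'$. The final field is a steady flow near $K'$, and it is as close to $v$ in $C^r(K)$ as we wish.

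Now exhaust $\Om$ by compact sets $K=K_0,K_1,\dots$, each contained in the interior of the next and each satisfying the hypothesis of the theorem. Starting from $u_0:=v$, we obtain steady flows $u_j$ near $K_j$ with
\[
\|u_{j+1}-u_j\|_{C^{r+j}(K_j)}<2^{-j-1}\eta\,.
\]
They converge in $C^\infty_{\rm loc}(\Om)$ to a divergence-free field $u$. The form $\cN(u)-F$ integrates to zero over every loop, so it is exact. This proves Theorem~\ref{T.main}.

\section{Proof of Lemma~\ref{L.fast}}\label{S.fast}

In Cartesian components, $\Lie_U-U\cdot\nabla$ acts on $1$-forms and on $2$-forms as a matrix of norm $\|DU\|$. Kato's inequality therefore gives, for a $p$-form $m$ with $p=1,2$,
\begin{equation}\label{kato}
\cK_p|m|\leq|\cL m|\,,\qquad\text{where }\ \cK_p\vp:=\ell^{p+2}\big(-\De+U\cdot\nabla-\|DU\|\big)(\ell^{-p}\vp)\,.
\end{equation}
The weight $W$ was designed to be a supersolution.

\begin{lemma}\label{L.barrier}
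If $x_0$ is large and $W'$ is either $W$ or $N^{7/8}W$, then $\cK_pW'\geq\frac\ep2NW'$ for $x\geq x_0$.
\end{lemma}

\begin{proof}
By~\eqref{geom}, on functions of $(x,y)$ the operator $\cK_p$ equals
\[
-\pd_x^2-\pd_y^2+N(\cos y\,\pd_x-\sin y\,\pd_y-1)
\]
plus $O(1/k)$ multiples of first and second derivatives and of $N\pd_x$, $N\sin y\,\pd_y$ and $N$. One checks that
\[
q_x^2+q_y^2=Nq\,,\qquad q_{xx}+q_{yy}=N/2\,,\qquad \cos y\;q_x-\sin y\;q_y=-q\,.
\]
Let $\tilde a$ be $a$ or $a+\frac78$, according to the choice of $W'$, and let $\mathcal DG:=-qG''-(q+\frac12)G'$. Since $|G^{(j)}|\lesssim(1+q)^{-j}G$, we find
\begin{equation}\label{KW}
\frac{\cK_pW'}{NW'}=\big(\tilde a+\tfrac12\big)\cos y-1+\frac{\mathcal DG}G+\big(1+O(\tfrac1k)\big)\,x\,|a'\sin y|+O\big(x^2N^{-1/2}+\tfrac1k\big)\,.
\end{equation}
Now $\mathcal D\e^{-q}=\frac12\e^{-q}$ and $\mathcal D(1+q)^{-1/2}\geq(\frac12-\frac1{1+q})(1+q)^{-1/2}$. Considering separately the cases $1+q\geq4/\ep$ and $1+q<4/\ep$, we get $\mathcal DG\geq(\frac12-\frac\ep4)G$. The sum of the first three terms in~\eqref{KW} is thus at least $(\tilde a+\frac12)\cos y-\frac12-\frac\ep4$, which exceeds $\ep$ near $y=0$ and near $y=\pi$. Elsewhere $|a'\sin y|$ is bounded below, and the fourth term dominates when $x$ is large.
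\end{proof}

In particular, $\cK_p$ obeys the comparison principle on each region $\{x_0\leq x'\leq x\leq x''\}$. We also need a gradient estimate that tolerates the large drift.

\begin{lemma}\label{L.grad}
If $|m|+N^{-1}|\cL m|\leq W$ for $x\geq x'$, where $x'\geq x_0$, then $|\nabla m|\lesssim N^{3/4}W$ for $x\geq x'+1$.
\end{lemma}

\begin{proof}
Center Cartesian coordinates at the point in question, with the value of $\ell$ there as the unit of length, and freeze $N$ at that point. Up to a factor close to~$1$, we have $\cL=-\De+V\cdot\nabla+O(N)$ with $|V|+|\nabla V|\lesssim N$. Put $s:=N^{-3/4}$ and
\[
\tilde m(t,\xi):=m\big(s\xi+s^2t\,V(0)\big)\,,\qquad |\xi|<1\,,\quad -1<t\leq0\,.
\]
The argument of $m$ stays in a ball of radius $O(N^{-1/2})$. On this ball $V-V(0)=O(N^{1/2})$, and $W$ varies by a bounded factor because $|\nabla\log W|\lesssim N^{1/2}$. Hence $\tilde m=O(W)$ solves a heat equation with bounded lower order coefficients and a source $O(W)$. Interior parabolic estimates give $|\nabla_\xi\tilde m(0,0)|\lesssim W$.
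\end{proof}

\subsubsection*{Rough sources}
Suppose that $g$ is supported in $\{x\geq x_0+3\}$ and that $|g|+|dg|\leq NW$. By~\eqref{kato}, Lemma~\ref{L.barrier} and the Fredholm alternative, the equation $\cL m=g$ in $\{x_0<x<x''\}$ has a unique solution with zero boundary values, and $|m|\leq2W/\ep$. Letting $x''\to\infty$ we get a solution in $\{x>x_0\}$ with the same bound. Comparison with $N^{7/8}W$ shows that it is unique in this class, so it is linear in $g$.

The form $\om:=dm$ satisfies $\cL\om=\ell^2d(\ell^{-2}g)=O(NW)$. By Lemma~\ref{L.grad}, $|\om|\lesssim N^{3/4}W$ for $x\geq x_0+1$. We can therefore compare $|\om|$ in this region with $CW+\eta N^{7/8}W$ and let $\eta\to0$, which gives $|\om|\lesssim W$. Applying Lemma~\ref{L.grad} again, $|\nabla\om|\lesssim N^{3/4}W$ for $x\geq x_0+2$. On bounded ranges of $x$, local $W^{2,p}$ estimates bound $m$ and $\om$ in $C^{3/2}$.

Finally, multiply $m$ by a cutoff that passes from $0$ to $1$ in $x_0+1\leq x\leq x_0+2$. Near this set $\cL m=0$, so all derivatives of $m$ are bounded there, and the commutator $e$ is bounded in $\cE$. This proves the lemma for such sources, with $\om^s=0$.

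\subsubsection*{Smooth sources}
Let $|g^s|_{80}\leq N^{1+\ep}$. Where $|y|\leq7\pi/8$ (modulo $2\pi$) we have $W\gtrsim N^\ep$, so there $g^s$ is already admissible as a rough source. It remains to remove it near the inflow sheets.

Let $t:=\rho\sin y=\Psi/N$. As $0.9<\rho<1.11$ in $T$, we can use $(x,t,z)$ as coordinates on each of the sectors $\{x\geq x_0,\ \cos y<0,\ |t|\leq0.6\}$. The part where $|t|\leq\frac12$ contains the points with $|y-\pi|\leq\pi/8$. Since $U\cdot\nabla\Psi=0$,
\[
U=-\gamma Z\,,\qquad Z:=\pd_x-t\pd_t\,,\qquad \gamma:=\ell^{-2}\kappa N\,,
\]
where $\kappa\geq\frac12$ has bounded derivatives.

Let $S^b$ be the class of functions or forms whose covariant derivatives, up to a specified order, are $O(N^b)$. For functions this means that $|\pd_x^i\pd_t^j\pd_z^l\vp|\lesssim N^{b+l/k}$, because $\sinh\tau$ is comparable to $N^{1/k}$. Likewise $k\ell$ is comparable to $N^{-1/k}$. These factors only shift exponents by $O(1/k)$. All the exponents below are congruent to $\ep$ modulo $1$ up to such shifts, so they stay away from the integers.

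For such an exponent $b<2$ and $\psi\in S^b$, the equation $Z\vp=\psi$ has a solution in $S^b$, with a loss of at most two derivatives. To see this, write $\psi=\sum_{0\leq j<b}\psi_j(x,z)\,t^j+\tilde\psi$ by Taylor's formula, and put
\[
\vp:=\sum_{0\leq j<b}t^j\int_{x_0}^x\e^{j(x-x')}\psi_j(x',z)\,dx'-\int_0^\infty\tilde\psi(x+s,\e^{-s}t,z)\,ds\,.
\]
The sum is in $S^b$ because $j<b$. The last integrand and its derivatives are $O(N^b\e^{(b-J)s})$, where $J$ is the least nonnegative integer larger than $b$.

The vector fields $Z$, $Y:=N^{-1}\pd_t$ and $\pd_z$ commute. In this frame the transport equation $\ell^2\Lie_Um=g$ is triangular:
\begin{gather*}
-\ell^2Z\big(\gamma\,m(Z)\big)=g(Z)\,,\qquad -\kappa N\,Z\big(m(\pd_z)\big)=g(\pd_z)\,,\\
-\kappa N\,Z\big(m(Y)\big)=g(Y)+\ell^2Y(\gamma)\,m(Z)\,.
\end{gather*}
Here $\ell^2Y(\gamma)\in S^0$. If $g\in S^b$, we obtain $m(Z),m(\pd_z)\in S^{b-1}$ and $m(Y)\in S^{b-2}$. That is, $m\in S^{b-1}$, and then $g-\cL m=\ell^2\De m\in S^{b-1}$. At most six derivatives are lost.

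Doing this three times, starting from $g^s$, we get $m^s$ with
\[
|m^s|_{51}\lesssim N^\ep\,,\qquad |g^s-\cL m^s|_1\lesssim N^{\ep-2}\lesssim NW
\]
in the sectors. Multiply $m^s$ by cutoffs that pass from $1$ to $0$ in $0.5\leq|t|\leq0.6$ and from $0$ to $1$ in $x_0+3\leq x\leq x_0+4$. Wherever a cutoff differs from $1$, the residual is $O(N^{1+\ep})$ in $C^1$, and either $|y|\leq7\pi/8$ or $x\leq x_0+4$. So $g^s+g^r-\cL m^s$ is a rough source of the kind treated above. Adding the corresponding solution to $m^s$ and setting $\om^s:=dm^s$, the lemma follows.

\section{Proof of Lemma~\ref{L.layer}}\label{S.layer}

We first work in a flat model, where $x\in\RR$, the variables $y,z$ keep their periods, and the metric is $dx^2+dy^2+dz^2$. Until part~(e), $\De$ and $\nabla$ refer to this metric. Let
\[
h:=N\cos y\,,\qquad \cL_0:=-\De+\Lie_{\nabla h}\,,\qquad \cL_\perp:=\cL_0+\pd_z^2\,.
\]
Fourier multipliers in $(y,z)$ will be estimated by the $L^1$ norms of their kernels on the line or the plane, so the periods play no role. We denote by $\Pi_\de$ a smooth frequency cutoff at scale $\de\leq1$, in the indicated variables. It equals $1$ on frequencies up to $\de/4$ and vanishes beyond $\de/2$.

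Let $\Si(\de,b)$ be the class of functions, or of forms with components, such that
\[
|\pd_x^i\pd_y^j\pd_z^l\vp|\lesssim\begin{cases}N^\de&\text{for }x\leq0\,,\\ N^b\mu^{-1-j}&\text{for }x\geq0\,.\end{cases}
\]
These bounds are required up to a fixed order. It is $100$ at the start, and the operations below leave it above $81$. Since $\mu^{-2}\leq N$ and $|\sin y|\leq2\mu$, the derivative $\pd_y$ raises $b$ by $\frac12$, while $\cL_0$ and $\cL_\perp$ raise it by $1$. Since $\mu$ decreases with $x$, the primitive $\cI:=\int_{-\infty}^x\cdot\;dx'$ preserves $\Si(\de,b)$ when $b>0$. A \emph{source} will be an element of $\Si(1,0)$ that vanishes for $x\geq x_*:=x_0+200$. We normalize $\|e\|_\cE=1$.

\subsubsection*{(a) The Poisson equation}
Suppose that $|\psi|_{n+1/2}\leq N^\de$ and that $\psi=0$ for $x\geq x_*$. Then $-\De\vp=\psi$ has a solution with $|\vp|_{n+5/2}\leq C_\de N^{\de/8}$ for $x\leq x_*+2$. Indeed, with $\Lambda:=(-\pd_y^2-\pd_z^2)^{1/2}$ and $\Pi_\de$ acting in $(y,z)$, take
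\[
\vp:=-\int_{-\infty}^x\frac{\sinh((x-x')\Lambda)}\Lambda\,\Pi_\de\psi(x')\,dx'+\int_{\RR}\frac{\e^{-|x-x'|\Lambda}}{2\Lambda}\,(1-\Pi_\de)\psi(x')\,dx'\,.
\]
The two multipliers have norms at most $C_\de\e^{3\de|x-x'|/4}$ and $C_\de\e^{-\de|x-x'|/8}$ on $L^\infty$. This bounds $\vp$, and Schauder estimates bound its derivatives.

Apply this to the components of a $1$-form $\psi$, and let $\chi(x)$ be a cutoff that equals $1$ up to the right end of the support of $\psi$ and vanishes one unit further. As $\nabla h=O(N)$,
\begin{equation}\label{smoothing}
|\psi-\cL_0(\chi\vp)|_{n+3/2}\leq C_\de N\,.
\end{equation}
Starting with $\psi=e$ and $\de=1$, we use~\eqref{smoothing} a hundred times. This gives a form $m^0$, supported in $\{x\leq x_*\}$ and with $|m^0|_{7/2}\lesssim N^{1/8}$, such that $g:=e-\cL_0m^0$ is a source of bounded norm.

\subsubsection*{(b) The scalar equation at high frequencies}
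On functions,
\[
\cL_0(\e^{h/2}\vp)=\e^{h/2}M\vp\,,\qquad M:=-\De+N^2/4\,,
\]
and $M$ is invariant under translations in $y$ and $z$. Let $\psi$ be a source such that the spectrum of $\e^{-h/2}\psi$ in $y$, or in $z$, avoids $(-\de/4,\de/4)$. We claim that $\cL_0\theta=\psi$ has a solution $\theta\in\Si(\de/8,-1)$ of norm at most $C_\de\|\psi\|$. The same proof will work for $\cL_\perp$ when the condition is on the spectrum in $y$.

Put $\vp:=\int_0^\infty\e^{-tM}(\e^{-h/2}\psi)\,dt$ and $\theta:=\e^{h/2}\vp$. On the functions considered, the heat semigroup in $(y,z)$ has norm at most $C_\de\e^{-\de^2t/32}$. The semigroup in $x$ is dominated by the free one, which multiplies $N^{\de/8}$ by $\e^{\de^2t/64}$. Hence $|\vp|\leq C_\de N^{\de/8}$. The same holds for the derivatives in $(y,z)$ and, by the equation, for all derivatives when $x\leq x_*+2$.

For $x\geq x_*+1$ we have $M\vp=0$, so derivatives of any order are bounded by powers of $N$. The Bessel functions $I:=I_0(N/2)$ and $K:=K_0(N/2)$ solve the same equation, and $I$ grows faster than any power of $N$. By the maximum principle, $\vp$ and its derivatives in $(y,z)$ are $O(K)=O(N^{-1/2}\e^{-N/2})$. Thus $\xi:=N^{1/2}\e^{N/2}\vp$ is bounded, with its derivatives in $(y,z)$. It satisfies
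\[
\xi_{xx}-(N+1)\xi_x=-\tfrac14\xi-\xi_{yy}-\xi_{zz}\,.
\]
Integrating this first order equation for $\xi_x$ from $x=+\infty$ gives $\xi_x=O(1/N)$. Differentiating and repeating, all derivatives of $\xi$ are bounded. Since $\theta=N^{-1/2}\e^{-q}\xi$ and $N\mu^2$ is comparable to $1+q$, the claim follows.

\subsubsection*{(c) The planar scalar equation}
We claim that for any source $\psi$ there is $\theta$ with $\cL_\perp\theta=\psi+\varrho$ and
\begin{equation}\label{planar}
\|(\theta,\nabla\theta)\|_{\Si(\de/8,0)}\leq C_\de\|\psi\|\,,\qquad \|(\varrho,\nabla\varrho)\|_{\Si(1,1)}\leq C\de\|\psi\|\,,
\end{equation}
where $C$ does not depend on $\de$. By~(b), we need only treat $\e^{h/2}\tilde\psi$, where $\tilde\psi:=\Pi_\de(\e^{-h/2}\psi)$ with the cutoff acting in $y$. Put
\[
\vp:=K\int_{-\infty}^xI\tilde\psi\,dx'+I\int_x^\infty K\tilde\psi\,dx'\,,\qquad c(y,z):=\int_\RR K\tilde\psi\,dx'\,.
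\]
Then $-\vp_{xx}+N^2\vp/4=\tilde\psi$. As $x\to-\infty$ we have $\vp\to c$ and $\vp_{xx}=O(N)$, so $\vp-c=O(N)$. For $x\geq x_*$, $\vp$ is $K$ times a function of $(y,z)$. Therefore
\[
\theta:=\e^{h/2}\vp-c
\]
and its gradient are bounded in $\Si(1,0)$, uniformly in $\de$. (The term $-c$ is the signal sent along the inflow sheets. It cancels the only part of the solution that would reach the exterior.) The error is
\[
\varrho=-\big(\e^{h/2}\vp_{yy}-c_{yy}\big)+N\sin y\;c_y\,.
\]
The bracket is the function $\theta$ associated with $\tilde\psi_{yy}$. Each derivative of $\tilde\psi$ in $y$ gains a factor $C\de$, so~\eqref{planar} holds.

\subsubsection*{(d) The equation for $1$-forms}
The operator $\cL_0$ acts on the $dz$ component as it does on functions, and it preserves horizontal forms $m=m_1\,dx+m_2\,dy$. Let $d_\perp$ be the differential in $(x,y)$, and define
\begin{gather*}
\rot_\perp m:=\pd_xm_2-\pd_ym_1\,,\qquad d_h^*m:=(h_x-\pd_x)m_1+(h_y-\pd_y)m_2\,,\\
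J\beta:=(\beta_y-h_y\beta)\,dx-(\beta_x-h_x\beta)\,dy\,.
\end{gather*}
Cartan's formula gives $\cL_\perp=d_\perp d_h^*+J\rot_\perp$ on horizontal forms. On functions one has $d_h^*d_\perp=\rot_\perp J=\cL_\perp$ and $d_h^*J=\rot_\perp d_\perp=0$. Hence $d_\perp$, $J$ and $\rot_\perp$ commute with $\cL_\perp$ and with $\cL_0$.

Split the source $g$ from~(a) as $g^{\rm hi}+g^{\rm lo}$, where $g^{\rm lo}:=\Pi_{\de'}g$ with the cutoff acting in $z$. All our operations preserve the spectrum in $z$. Subscripts $\perp$ and $3$ denote the horizontal part and the $dz$ component.

For the high frequencies, use~(b) to solve $\cL_0\alpha=d_h^*g^{\rm hi}_\perp$, $\cL_0\beta=\rot_\perp g^{\rm hi}_\perp$ and $\cL_0\theta_0=g_3^{\rm hi}$. Set
\[
m^{\rm hi}:=(-\pd_z^2)^{-1}\big(g^{\rm hi}_\perp-d_\perp\alpha-J\beta\big)+\theta_0\,dz\,.
\]
The identities above give $\cL_0m^{\rm hi}=g^{\rm hi}$ and $\rot_\perp m_\perp^{\rm hi}=\beta$. So both $m^{\rm hi}$ and $dm^{\rm hi}$ lie in $\Si(\de'/8,0)$.

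For the low frequencies, use~(c) to solve $\cL_\perp\theta_1=\rot_\perp g^{\rm lo}_\perp+\varrho_1$ and $\cL_\perp\theta_2=g_3^{\rm lo}+\varrho_2$. Set
\[
m^{\rm lo}:=\cI\theta_1\,dy+\theta_2\,dz\,,\qquad H:=\cI\big[(g^{\rm lo}-\cL_\perp m^{\rm lo})(\pd_x)\big]\,.
\]
The horizontal part of $\cL_\perp m^{\rm lo}+d_\perp H-g^{\rm lo}$ has no $dx$ component, decays as $x\to-\infty$ and has curl $\varrho_1$. It therefore equals $\cI\varrho_1\,dy$. Thus $\cL_0m^{\rm lo}+dH=g^{\rm lo}+e_1+e_2$ with
\[
e_1:=\cI\varrho_1\,dy+\varrho_2\,dz\,,\qquad e_2:=-\pd_z^2m^{\rm lo}+\pd_zH\,dz\,.
\]
By~\eqref{planar}, $m^{\rm lo}$ and $dm^{\rm lo}$ are in $\Si(\de/8,\ep/2)$. Consequently $H$ and, by the identity just proved, $d_\perp H$ are in $\Si(\de/8,1+\ep/2)$. These norms are at most $C_\de$. As $\pd_z$ gains a factor $C\de'$,
\[
\|(e_1,de_1)\|_{\Si(1,1)}\leq C\de\,,\qquad \|(e_2,de_2)\|_{\Si(\de/8,1+\ep/2)}\leq C_\de\,\de'\,.
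\]
The error $e_2$ decays too slowly on the left. We multiply it by a cutoff that passes from $1$ to $0$ in $0\leq x\leq1$, and remove this part using~\eqref{smoothing} with $\de/8$ in place of~$\de$.

Let $\de_0:=\min\{\de/64,\de'/8\}$. We have found $m^1$ and $H$ such that
\begin{equation}\label{model}
\cL_0(m^0+m^1)+dH=e+\tilde e\,,\qquad \|(\tilde e,d\tilde e)\|_{\Si(1,1+\ep/2)}\leq C\de+C_\de\,\de'\,.
\end{equation}
Here $m^1,dm^1\in\Si(\de_0,\ep/2)$ and $H\in\Si(\de_0,1+\ep/2)$, with norms at most $C_{\de,\de'}$.

\subsubsection*{(e) Return to the torus}
Take $X>x_*$ and a cutoff $\chi_X(x)$ that passes from $1$ to $0$ in $X\leq x\leq X+1$. Multiplying $m^0+m^1$ and $H$ by $\chi_X$ replaces $\tilde e$ by $\chi_X\tilde e+e_X$, where
\[
e_X:=[\cL_0,\chi_X]\,m^1+H\,d\chi_X\,.
\]
On the support of $e_X$ we have $de_X=\cL_0\,d(\chi_Xm^1)-d(\chi_X\tilde e)$. So $e_X$ and $de_X$ have norm at most $C_{\de,\de'}$ in $\Si(1,1+\ep/2)$, uniformly in $X$.

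When $k$ is large compared with $X$, the flat norms and those of $\hat g$ are uniformly equivalent on $\{-k/2\leq x\leq X+1\}$. Split $\chi_X\tilde e+e_X$ with cutoffs in $x$. The part in $\{x\leq-k/4\}$ is exponentially small, and the part between $-k/3$ and $x_0+5$ belongs to $\cE$. Split the part in $\{x\geq x_0+4\}$ with a periodic cutoff in $y$. Where $|y|\geq\pi/4$, all its derivatives are $O(N^{1+\ep/2})$. Where $|y|\leq\pi/2$, it is $O(N^{1+\ep/2}/\mu)=O(N^{1-\ep/2}W)$, and so is its differential. We get in this way an element of $\cF$ of norm at most
\[
C\de+C_\de\,\de'+C_{\de,\de'}\,\e^{-\ep X/2}\,.
\]
Choosing $\de$, then $\de'$, then $X$, we make this less than $\eta/2$.

Now cut off also in $-k/2\leq x\leq-k/2+1$, which produces exponentially small errors, and call the results $m$ and $H$. They are defined on $\RR^3\setminus\Ga$, and $\|dm\|_\cX\lesssim1$ because $X$ is fixed. We have $\cL m\equiv\cL m+\ell^2d(\ell^{-2}H)$, and by~\eqref{geom}
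\[
\big|\cL m+\ell^2d(\ell^{-2}H)-\cL_0m-dH\big|_{3/2}\lesssim\frac{1+|x|}k\,N^{\de_0}\,.
\]
Split this difference with a cutoff in $-1\leq x\leq0$. The right part is $O(1/k)$ in $\cF$. The left part is $O(k^{-1/12})$ in $\cO$, since a unit interval in $x$ corresponds to a shell of volume $O(1/k)$. We also put the exponentially small errors in $\cO$. The lemma is proved.

\section{Proof of Lemma~\ref{L.velocity}}\label{S.velocity}

We use the classical Carleman estimate for the Laplacian~\cite[Chapter VIII]{Ho63}. The function $\tau$ has no critical points in the closure of $Q:=\{2<\tau<\tau_1+3\}$. Hence, if $\psi:=\e^{c_1(\tau-3)}-1$ with $c_1$ large enough, then
\begin{equation}\label{carleman}
s^3\|\e^{s\psi}\xi\|_{L^2}^2+s\|\e^{s\psi}\nabla\xi\|^2_{L^2}\leq C\|\e^{s\psi}\De\xi\|^2_{L^2}
\end{equation}
in Euclidean norms, for all $\xi\in C^\infty_c(Q)$ and all large $s$. Take $c_2$ such that $c_1(\tau-3)\leq\psi\leq c_2(\tau-3)$ for $3\leq\tau\leq\tau_1+3$, and set
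\[
s:=\frac k{20c_2}\,,\qquad b:=\frac{c_1}{20c_2}\,,\qquad \ep:=\frac b{240}\,.
\]
This is the value of $\ep$ announced in Step~1. In $Q$ we have $\e^{s\psi}\lesssim(1+N)^{1/20}$, and $\e^{s\psi}\gtrsim N^b$ where $x\geq0$. Let $\om:=dm$ have norm $1$ in $\cX$.

\subsubsection*{A small primitive}
Let $\Theta_t$ be the flow of $V:=\pd_x+\pd_y$, and put
\[
m':=\int_0^\infty\Theta_{-t}^*(i_V\om)\,dt\,.
\]
Then $dm'=\om$. The closed form $m-m'$ vanishes for $x\leq-k/2$, so it is exact. The lines of $V$ cross the wakes transversally, and $|\om|\lesssim N^{2\ep}/\mu$ for $x\geq0$. Each crossing costs a factor $O(1+x)$, so $|m'|\lesssim(1+N)^{3\ep}$ in $Q$. With a cutoff in $x$, write $m'=m_1+m_2$, where $N\lesssim k^{20/b}$ on the support of $m_1$ and $N\geq k^{20/b}$ on that of $m_2$. Then
\[
|m_1|\lesssim k^{1/4}\,,\qquad \e^{-s\psi}|m_2|\lesssim k^{-10}\,.
\]

\subsubsection*{Correcting the divergence}
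Let $w_1$ be the Leray projection of $m_1$ in $\RR^3$. This projection is bounded on $L^{12}$, and unit balls of $\hat g$ centered in $D$ have volume comparable to $k^{-3}$. So the mean of $|w_1|$ over any such ball is $O(k^{1/4}k^{1/4})=O(k^{1/2})$.

By~\eqref{carleman} and the Riesz representation theorem, there is a function $\vp$, linear in $m_2$, with $\De\vp=-\Div m_2$ in $Q$ and $\|\e^{-s\psi}\vp\|_{L^2(Q)}\lesssim k^{-9}$. By Caccioppoli's inequality, the mean of $|m_2|+|d\vp|$ over unit balls of $\hat g$ away from $\pd Q$ is $O(k^{-7}\e^{s\psi})$. Let $\chi(\tau)$ pass from $0$ to $1$ in $2.2\leq\tau\leq2.4$. Near this set $\vp$ is harmonic and exponentially small. Hence $j:=\Div(m_2+d(\chi\vp))$, which is supported there, is $O(\e^{-ck})$ with its derivatives. Let $\vp_1$ be the Newton potential with $\De\vp_1=j-(\int j)\,\de_{\bp_0}$, where $\de_{\bp_0}$ is the Dirac mass at a point of $\Ga$. We define
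\[
w:=w_1+m_2+d(\chi\vp-\vp_1)\,.
\]
Then $w-m$ is exact and $\Div w=0$ in $\{\tau<\tau_1+3\}$. The flux of $w$ across $\{\tau=\tau_1\}$ vanishes, because $w_1$ is divergence-free in $\RR^3$ and $\nabla\vp_1=O(|\bp|^{-3})$ at infinity. The mean of $|w|$ over unit balls centered in $D$ is $O(k^{1/2}(1+N)^{1/20})$.

\subsubsection*{Pointwise bounds}
For $x\leq x_0+5$, Schauder estimates for the system $dw=\om$, $\Div w=0$ give $|w|_{3/2}\lesssim k^{1/2}$. For $x\geq x_0+3$, the localized Biot--Savart formula bounds $|w(\bp)|$ by a mean of $|w|$ plus the integral of $|\om(\bp')|\operatorname{dist}(\bp,\bp')^{-2}$ over a unit ball. Integrating first in $x'$ and $z'$, this integral is at most
\begin{equation}\label{BS}
CN^{2\ep}\int_{|y-y'|\leq2}\frac{1+\big|\log|y-y'|\big|}{|\sin(y'/2)|+N^{-1/2}}\,dy'\lesssim x^2N^{2\ep}\lesssim N^{1/20}\,.
\end{equation}
So $|w|\lesssim k^{1/2}N^{1/20}$.

It remains to split $w$. Cover $D\cap\{x\geq x_0+4\}$ by balls of a fixed radius, so small that $a(y)$ oscillates by at most $\frac1{20}$ on each of the concentric balls of triple radius. On such a triple ball, $\sup W\lesssim N^{1/2+1/20}\inf W$, and by interpolation the $C^{1/10}$ norm of $\om^r$ is $O(N^{3/40}\sup W)$. Let $\chi$ be supported in the triple ball and equal to $1$ on the double one. Regarding $\om^r$ as a vector field, put $w^r:=\rot(-\De)^{-1}(\chi\om^r)$. Then $|w^r|\lesssim N^{1/20}$ by~\eqref{BS}, and
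\[
|w^r|_1\lesssim N^{3/40}\sup W\lesssim N^{3/4}\min\{1,W\}\,.
\]
The difference $w^s:=w-w^r$ solves $-\De w^s=\rot\om^s$ in the double ball. Hence $|w^s|_{50}\lesssim k^{1/2}N^{1/20}$ in the original one. Patching these decompositions with a partition of unity completes the proof.

\section{Proof of Theorem~\ref{T.push}}\label{S.push}

The statement is invariant under isometries and under the scaling $u(\bp)\mapsto cu(c\bp)$, so we may assume that $\Ga$ is the unit circle. Choose $\tau_1\geq5$ with $\{\tau\geq\tau_1-1\}\subset T'$. Replace $B$ by a ball centered at the origin that contains $K$, the set $\{\tau\geq2\}$ and the closure of the given ball. Constants may now depend on $u$ and $F_0$. We need two more lemmas. The first concerns the linearization at $u$,
\[
\mathcal Pw:=-\De w+i_u\,dw+i_w\,du\,.
\]

\begin{lemma}\label{L.outer}
To each $o\in\cO$ one can assign linearly a divergence-free field $w$ in $3B$ such that $\ell^2\mathcal Pw\equiv o$ and $\|w\|_\cY\lesssim k\|o\|_\cO$. Moreover $|dw|_{3/2}\lesssim\|o\|_\cO$ in $D$, and $|dw|_{80}\lesssim\|o\|_\cO$ in $D\cap\{x\geq x_0+3\}$.
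\end{lemma}

\begin{proof}
Consider $(w,\Pi)\mapsto\mathcal Pw+\nabla\Pi$ for divergence-free $w\in W^{2,12}(4B)$ vanishing on the boundary and $\Pi\in W^{1,12}(4B)$. This is a compact perturbation of the Stokes operator, so its range is closed and of finite codimension in $L^{12}(4B)$. An element $\xi$ of the annihilator is smooth in $4B$ and satisfies
\[
-\De\xi+\rot(u\times\xi)+\xi\times\rot u+\nabla\pi=0\,,\qquad\Div\xi=0\,.
\]
Taking the divergence, we see that $|\De\xi|+|\De\pi|\lesssim|\xi|+|\nabla\xi|+|\nabla\pi|$ in Euclidean norms. By unique continuation for such inequalities~\cite{Ar57}, $\xi$ cannot vanish in $4B\setminus\overline{3B}$ unless it is zero. Thus finitely many forces supported in this shell span a complement of the range. So there is a bounded linear map $L^{12}(3B)\to W^{2,12}(3B)$, independent of $k$, that inverts $\mathcal P$ in $3B$ modulo gradients.

We apply it to $\ell^{-2}o$, whose Euclidean $L^{12}$ norm is $O(k^2\|o\|_\cO)$. By Sobolev embedding, $w$ obeys the same bound in the Euclidean $C^{1,3/4}$ norm. In terms of $\hat g$, this gives $k^{-1}|w|_{3/2}+|dw|_{1/2}\lesssim\|o\|_\cO$. Now $|u|_n\lesssim k^{-1}$ and $|du|_n\lesssim k^{-2}$ for every $n$, and
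\[
-\De\,dw=d(\ell^{-2}o-i_u\,dw-i_w\,du)\,.
\]
Schauder estimates on unit balls of $\hat g$ give the bound for $|dw|_{3/2}$. Where $o=0$ they can be iterated, and they bound all derivatives of $k^{-1}w$ and $dw$.
\end{proof}

Let $\ip$ denote contraction with respect to $\hat g$, so that $w\ip\om=\ell^2i_w\om$. Fix $\chi\in C^\infty_c(2B\cap\{\tau<\tau_1+1\})$ equal to $1$ on $B\cap\{\tau\leq\tau_1\}$. Using cutoffs in $-1<x<0$ and in $x_0+4<x<x_0+5$, we split $\chi\,w\ip\om$ into three parts, to be measured in $\cO$, $\cE$ and $\cG$.

\begin{lemma}\label{L.bilinear}
If $\|w\|_\cY\leq1$ and $\|\om\|_\cX\leq1$, these parts are $O(k^{11/12})$ in $\cO$ and $O(1)$ in $\cF$. If instead $|\om|_{3/2}\leq1$ in $D$ and $|\om|_{50}\leq1$ in $D\cap\{x\geq x_0+3\}$, they are $O(k)$ in $\cO$ and $O(1)$ in $\cF$.
\end{lemma}

\begin{proof}
The bounds in $\cO$ and $\cE$ follow from the definitions, since the $L^{12}$ norm of $N^{\de_0}$ on $\{x\leq0\}$ is $O(k^{-1/12})$. For $x\geq x_0+4$, write
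\[
w\ip\om=w\ip\om^r+w^r\ip\om^s+w^s\ip\om^s\,,
\]
with $\om^r=0$ in the second case. The first two terms are $O(N^{4/5}W)$ in $C^1$, so they are admissible rough sources. The third is $O(N^{1/10})$ in $C^{50}$. We mollify it locally at scale $N^{-1/40}$, with a kernel whose moments of orders $1$ to $50$ vanish. The result is $O(N^{1/10+30/40})=O(N)$ in $C^{80}$. The remainder is $O(N^{1/10-49/40})=O(NW)$ in $C^1$.
\end{proof}

Let us now solve the nonlinear equation. Given $(o,f)\in\cO\oplus\cF$, let $w_1$ be the field that Lemma~\ref{L.outer} assigns to $o$. Let $w_2$ be the field that Lemma~\ref{L.velocity} assigns to $\mathcal Sf$. In $D$, put
\[
u':=u+U+w_1+w_2\,.
\]
Since $dU=0$ and $\De U=0$, Theorem~\ref{T.linear} gives
\[
\ell^2\big(\cN(u')-\cN(u)-F_0\big)\equiv o+f+\mathcal Rf-\Xi\,,
\]
where
\[
\Xi:=\ell^2F_0-U\ip(du+dw_1)-w_2\ip du-(w_1+w_2)\ip dw_1-(u+w_1+w_2)\ip dw_2\,.
\]
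We split $\chi\Xi$ into parts $\Xi_\cO\in\cO$ and $\Xi_\cF\in\cF$ as above, with one exception: for the term containing $U$, the first cutoff is placed at $x=-k/4$. The part of this term in $\cO$ is then exponentially small. Its part in $\cF$ is controlled because $|U|_n\lesssim N$. The term $\ell^2F_0$ is $O(k^{-3})$ with all its derivatives and vanishes for $x\leq0$. We look for a fixed point of the map
\[
(o,f)\mapsto(o',f'):=(\Xi_\cO-\mathcal Rf,\ \Xi_\cF)\,.
\]

Write $\fo:=k^2\|o\|_\cO$ and $\ff:=k^2\|f\|_\cF$, and define $\fo',\ff'$ in the same way. The velocities satisfy
\begin{equation}\label{vel}
\|u\|_\cY\lesssim k^{-1}\,,\qquad\|w_1\|_\cY\lesssim k^{-1}\fo\,,\qquad\|w_2\|_\cY\lesssim k^{-3/2}\ff\,.
\end{equation}
The vorticities $du$ and $dw_1$ fall under the second case of Lemma~\ref{L.bilinear}, with sizes $k^{-2}$ and $k^{-2}\fo$. The vorticity $dw_2=d\mathcal Sf$ falls under the first, with size $k^{-2}\ff$. Therefore
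\begin{align*}
\ff'&\leq C_1\big[1+\fo+k^{-1}(1+\fo+\ff)^2\big]\,,\\
\fo'&\leq C_1\big[\fo^2+k^{-1/12}(1+\fo+\ff)^2\big]\,.
\end{align*}
The map is a polynomial of degree two, and these estimates hold for its constant, linear and bilinear terms separately. Equip $\cO\oplus\cF$ with the norm $\ff+k^{1/24}\fo$. For large $k$ the map sends the closed ball of radius $2C_1$ into itself, with Lipschitz constant $O(k^{-1/24})$. It has a fixed point.

At the fixed point, $\cN(u')-\cN(u)-F_0$ is exact and $\Div u'=\Div u$ in $B\cap\{\tau<\tau_1\}$. As $u'$ is $C^1$, interior regularity for the Stokes system shows that $u'$ and the pressure are smooth there. By~\eqref{vel}, on a fixed neighborhood of $K$ the Euclidean length of $u'-u$ is
\[
O(\e^{-ck}+\fo+k^{-1/2}\ff)=O(k^{-1/24})\,.
\]
On this neighborhood $u'-u$ solves an unforced Navier--Stokes system with fixed smooth lower order terms. Interior estimates then show that it tends to zero in $C^r(K)$.

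Finally, fix $k$ large. The field $u'-u$ has zero flux across the tori $\tau=\text{const}$, so it is a curl in $\{\tau_1-1<\tau<\tau_1\}$. We cut off its vector potential and the pressure in this shell. This extends $u'$ smoothly to $B$, with $\Div u'=\Div u$, and the equation fails only by a smooth force $F_1$ supported in $\{\tau\geq\tau_1-1\}$. A last cutoff outside the original ball defines $u'$ in $\RR^3$. The theorem is proved.

\section{Applications and examples}\label{S.examples}

In this section $F=0$ and norms are Euclidean. To handle unbounded links we need better-than-uniform approximation, in the spirit of~\cite{BG88,EP12}.

\begin{theorem}\label{T.better}
Let $(S_j)$ be a locally finite family of disjoint, compact, connected subsets of $\RR^3$ with connected complements, and let $v$ be a steady flow near their union. For any integers $r_j$ and numbers $\eta_j>0$ there is a steady flow $u$ in $\RR^3$ with $\|u-v\|_{C^{r_j}(S_j)}<\eta_j$ for all $j$.
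\end{theorem}

\begin{proof}
Take the union of the closed ball of radius $n$ with the sets $S_j$ that meet it, and add the bounded components of the complement. Call the result $K_n$, and let $K_0:=\emptyset$. Each $S_j$ is either contained in $K_n$ or disjoint from it. By Alexander duality, a finite disjoint union of compact sets with connected complements has connected complement. So Theorem~\ref{T.main} gives inductively a steady flow $u_{n+1}$ in $\RR^3$ that approximates $u_n$ on $K_n$ and $v$ on the sets $S_j\subset K_{n+1}\setminus K_n$. If the errors decrease fast enough, in norms of increasing order, $u_n$ converges to the required flow.
\end{proof}

Call a periodic orbit of a divergence-free field \emph{twisted} if it is elliptic, its nontrivial multipliers are not roots of unity of order at most $4$, and the first Birkhoff invariant of its return map is nonzero. A divergence-free field that is sufficiently close in $C^{r+5}$ has a twisted orbit $C^r$-close to the given one. By Moser's twist theorem~\cite{SM71}, a twisted orbit is the core of arbitrarily thin invariant solid tori.

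\begin{lemma}\label{L.twist}
Every analytic knot is a twisted orbit of a field $V$ that satisfies $\rot V=0$ and $\Div V=0$ in a neighborhood of it.
\end{lemma}

\begin{proof}
Use tubular coordinates $(s,\zeta)$, where $s$ is arc length and $\zeta=\xi_1+i\xi_2$ refers to a periodic analytic orthonormal frame of the normal planes. Given periodic analytic functions $a_1,a_2$, the Cauchy--Kowalewski theorem provides a harmonic function $\vp$ with $\vp=s+\frac12a_1(s)\xi_1^2$ and $\pd_{\xi_2}\vp=a_2(s)\xi_1$ on the strip $\xi_2=0$. By uniqueness $\vp-s$ is single-valued, and the knot is an orbit of $\nabla\vp$.

In a parallel normal frame, the linearized transverse flow is generated by the normal Hessian of $\vp$. This is the traceless symmetric matrix determined by $a_1,a_2$. Exponentials of such matrices generate $\mathrm{SL}_2(\RR)$, so the possible monodromies are dense in this group. We choose one that is elliptic, has no resonances of order at most $4$, and is not orthogonal. The linearized orbits that start on an invariant ellipse can be written as $\zeta=\alpha(s)\e^{i\vartheta}+\beta(s)\e^{-i\vartheta}$. Since the ellipse is not a circle, $\alpha\beta\neq0$ at $s=0$.

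For any periodic analytic $c(s)$, the same argument gives a harmonic function $\Real(c(s)\zeta^4)+O(|\zeta|^5)$. Adding it to $\vp$ changes the equation for $d\zeta/ds$, up to terms of fourth order, by the Hamiltonian vector field of $\Imag(c\,\zeta^4)$. The $2$-jet of the return map does not change. The Birkhoff invariant changes by a nonzero multiple of the average of this Hamiltonian over $s$ and $\vartheta$, that is, of $\int\Imag(c\,\alpha^2\beta^2)\,ds$. For a suitable $c$ the invariant is nonzero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.knots}]
After a small diffeomorphism, we may assume that the components $L_j$ of $L$ are analytic. Take a locally finite family of disjoint closed tubular neighborhoods $T_j$, near which the fields $V_j$ of Lemma~\ref{L.twist} are defined. As $H^2(T_j)=0$, there is a divergence-free field $A_j$ with $\rot A_j=V_j$. For any constant $R$, the field $w:=RV_j+A_j$ satisfies
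\[
\De w=0\,,\qquad\Div w=0\,,\qquad\rot w=V_j\,.
\]
We fix $R$ so large that $w/R$ is close to $V_j$.

For small $t$, the contraction principle in $C^{r+7,1/2}(T_j)$ solves the Stokes problem
\[
-\nu\De w'+\nabla\pi=-\big((w+tw')\cdot\nabla\big)(w+tw')\,,\qquad\Div w'=0\,,\qquad w'|_{\pd T_j}=0\,,
\]
with $w'$ bounded uniformly in $t$. Then $v:=tw+t^2w'$ is a steady flow in the interior of $T_j$, and both $v/(tR)$ and $t^{-1}\rot v$ are close to $V_j$. So $v$ and $\rot v$ have twisted orbits as $C^r$-close to $L_j$ as we wish. Apply Theorem~\ref{T.better} on slightly smaller tubes, with errors so small that these orbits persist. Each of them is a $C^r$-small normal graph over $L_j$, hence the image of $L_j$ under a small diffeomorphism supported in $T_j$. These diffeomorphisms combine to give $\Phi_1$ and $\Phi_2$.
\end{proof}

\begin{example}
There are countably many isotopy classes of finite links, so a single locally finite link contains them all. Theorem~\ref{T.knots} gives one unforced steady flow in $\RR^3$ with stream lines, vortex lines and vortex tubes of every knot and link type. This answers the viscous version of a question of Etnyre and Ghrist~\cite{EG00}, which was settled for the Euler equation in~\cite{EP12}.
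\end{example}

\begin{example}
There is a \emph{universal} steady flow. The steady flows in $\RR^3$ form a separable metric space for the $C^\infty_{\rm loc}$ topology, so we can choose a sequence $(v_j)$ that accumulates at each of them. Place a translate of $v_j$ on a ball of radius $j$, with these balls disjoint, and apply Theorem~\ref{T.better} with $r_j=j$ and $\eta_j=1/j$. By Theorem~\ref{T.main}, the translates of the resulting flow approximate every unforced steady flow on every compact set with connected complement.
\end{example}

\begin{example}
The topological hypothesis in Theorem~\ref{T.main} cannot be dropped. The field $\bp/|\bp|^3$ is an unforced steady flow near the unit sphere. Its flux across the sphere is $4\pi$, so it is not a uniform limit there of divergence-free fields in $\RR^3$.
\end{example}

\begin{thebibliography}{99}\frenchspacing

\bibitem{AL12}
A. Alarc\'on, F.J. L\'opez, Minimal surfaces in $\RR^3$ properly projecting into $\RR^2$, J. Differential Geom. 90 (2012) 351--381.

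\bibitem{Ar57}
N. Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, J. Math. Pures Appl. 36 (1957) 235--249.

\bibitem{BG88}
T. Bagby, P.M. Gauthier, Approximation by harmonic functions on closed subsets of Riemann surfaces, J. Anal. Math. 51 (1988) 259--284.

\bibitem{BFP23}
P. Berger, A. Florio, D. Peralta-Salas, Steady Euler flows on $\RR^3$ with wild and universal dynamics, Comm. Math. Phys. 401 (2023) 937--983.

\bibitem{Co96}
J.-M. Coron, On the controllability of 2-D incompressible perfect fluids, J. Math. Pures Appl. 75 (1996) 155--188.

\bibitem{CF96}
J.-M. Coron, A.V. Fursikov, Global exact controllability of the 2D Navier--Stokes equations on a manifold without boundary, Russian J. Math. Phys. 4 (1996) 429--448.

\bibitem{ELP17}
A. Enciso, R. Luc\`a, D. Peralta-Salas, Vortex reconnection in the three dimensional Navier--Stokes equations, Adv. Math. 309 (2017) 452--486.

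\bibitem{EPP26}
A. Enciso, J. Pe\~nafiel-Tom\'as, D. Peralta-Salas, Counterexamples to Grad's conjecture of any knot type, arXiv:2611.21574.

\bibitem{EP12}
A. Enciso, D. Peralta-Salas, Knots and links in steady solutions of the Euler equation, Ann. of Math. 175 (2012) 345--367.

\bibitem{EP15}
A. Enciso, D. Peralta-Salas, Existence of knotted vortex tubes in steady Euler flows, Acta Math. 214 (2015) 61--134.

\bibitem{EG00}
J. Etnyre, R. Ghrist, Contact topology and hydrodynamics III. Knotted orbits, Trans. Amer. Math. Soc. 352 (2000) 5781--5794.

\bibitem{Ga11}
G.P. Galdi, \emph{An introduction to the mathematical theory of the Navier--Stokes equations. Steady-state problems}, 2nd ed., Springer, New York, 2011.

\bibitem{GH12}
O. Glass, T. Horsin, Prescribing the motion of a set of particles in a three-dimensional perfect fluid, SIAM J. Control Optim. 50 (2012) 2726--2742.

\bibitem{Hi25}
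M. Higaki, An $L^2$-quantitative global approximation for the Stokes initial-boundary value problem, arXiv:2511.16079.

\bibitem{HS24}
M. Higaki, F. Sueur, A Runge-type approximation theorem for the 3D unsteady Stokes system, arXiv:2408.17228.

\bibitem{Ho63}
L. H\"ormander, \emph{Linear partial differential operators}, Springer, Berlin, 1963.

\bibitem{KNSS09}
G. Koch, N. Nadirashvili, G.A. Seregin, V. \v Sver\'ak, Liouville theorems for the Navier--Stokes equations and applications, Acta Math. 203 (2009) 83--105.

\bibitem{La56}
P.D. Lax, A stability theorem for solutions of abstract differential equations, and its application to the study of the local behavior of solutions of elliptic equations, Comm. Pure Appl. Math. 9 (1956) 747--766.

\bibitem{Le33}
J. Leray, \'Etude de diverses \'equations int\'egrales non lin\'eaires et de quelques probl\`emes que pose l'hydrodynamique, J. Math. Pures Appl. 12 (1933) 1--82.

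\bibitem{Ma56}
B. Malgrange, Existence et approximation des solutions des \'equations aux d\'eriv\'ees partielles et des \'equations de convolution, Ann. Inst. Fourier 6 (1955--1956) 271--355.

\bibitem{Mo85}
H.K. Moffatt, Magnetostatic equilibria and analogous Euler flows of arbitrarily complex topology. I. Fundamentals, J. Fluid Mech. 159 (1985) 359--378.

\bibitem{SM71}
C.L. Siegel, J.K. Moser, \emph{Lectures on celestial mechanics}, Springer, Berlin, 1971.

\bibitem{Wi82}
E. Witten, Supersymmetry and Morse theory, J. Differential Geom. 17 (1982) 661--692.

\end{thebibliography}
\end{document}
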